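\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}

\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\ocap}{\operatorname{ocap}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Fol}{\operatorname{Fol}}

\title[Radius of comparison and F{\o}lner functions]{The radius of comparison is half the mean dimension for groups whose F{\o}lner function is at most an iterated exponential}
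\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $G$ be an infinite finitely generated group whose F{\o}lner function is bounded by a tower of exponentials of some fixed height. We prove the Phillips--Toms conjecture for~$G$: every free minimal action of $G$ on a compact metric space~$X$ satisfies $\rc (C^* (G, X)) = \frac{1}{2} \mdim (X, G)$. In particular, the crossed product is $\mathcal{Z}$-stable exactly when the mean dimension is zero. No algebraic assumption is made on~$G$. The proof constructs Rokhlin towers by means of an isoperimetric inequality in nonfree factors of~$X$.
\end{abstract}

\maketitle

Let $G$ be a countably infinite amenable group acting freely and minimally on a compact metric space~$X$. The mean dimension $\mdim (X, G)$ of \cite{LW} counts the real parameters per group element needed to describe an orbit. The radius of comparison $\rc (A)$ of \cite{To} measures how far traces are from determining the Cuntz order on a C*-algebra~$A$. The examples of Giol and Kerr~\cite{GK} linked the two, and Phillips and Toms conjectured that
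\begin{equation}\label{Eq_PT}
\rc (C^* (G, X)) = \tfrac{1}{2} \mdim (X, G).
\end{equation}
Closely tied to this is the question of which of these crossed products absorb the Jiang--Su algebra~$\mathcal{Z}$, and so are classified by their Elliott invariants.

For $G = \Z$ the conjecture is now a theorem. Elliott and Niu~\cite{EN1} treated mean dimension zero, Phillips~\cite{Ph} proved the upper bound $1 + 36 \cdot \mdim$, and Niu~\cite{Ni1} proved the sharp upper bound. After the cohomological lower bounds of Hirshberg and Phillips~\cite{HP}, the sharp lower bound was obtained in~\cite{OAI}.

For general~$G$, the papers \cite{Ni1} and~\cite{EN2} reduce~(\ref{Eq_PT}) to two dynamical conditions, the uniform Rokhlin property and comparison. What remains is to build Rokhlin towers in spaces of infinite dimension. For arbitrary free minimal actions, this was done by Niu~\cite{Ni2} for $\Z^d$, and by Naryshkin~\cite{Na} for groups with finite conjugacy classes. These arguments start from an open set with many disjoint translates, and they need its translates to have the same property. That fails when $G$ has an infinite conjugacy class, and Problem~F of~\cite{Na} asks what happens then.

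We solve this problem under a purely geometric hypothesis. Let $G$ have a finite symmetric generating set~$S$. For a finite subset $A$ of a $G$-set, put
\[
\partial (A) = | \{ (a, s) \in A \times S \colon s a \notin A \} |.
\]
The F{\o}lner function $\Fol (n)$ is the least size of a nonempty finite set $T \subset G$ with $\partial (T) \leq | T | / n$. Set $\exp_0 (r) = r$ and $\exp_{j + 1} (r) = 2^{\exp_j (r)}$. We say that $G$ has \emph{finite F{\o}lner height} if there is $j$ such that
\[
\Fol (n) \leq \exp_j (n) \quad \text{for infinitely many } n.
\]
This does not depend on~$S$, since changing $S$ changes $\partial$ by a bounded factor.

Our main result (Theorem~\ref{T_Main}) is that \emph{(\ref{Eq_PT}) holds for every free minimal action of every infinite finitely generated group of finite F{\o}lner height}. For these actions we also find that mean dimension zero, the small boundary property, almost finiteness, and $\mathcal{Z}$-stability are equivalent, and that the sharp embedding theorem for cubical shifts holds.

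A bound $\Fol (n) \leq \exp_j (n)$ for all large~$n$ is invariant under quasi-isometry. It passes to finitely generated subgroups, quotients, direct products, and wreath products (see~\cite{Er1}), so it holds for finitely generated solvable groups. It also holds far outside the elementary amenable groups. Examples are the groups generated by bounded automata, such as the Basilica group~\cite{BKN}, and the finitely generated subgroups of topological full groups of minimal subshifts of complexity $O (n^{\alpha})$ with $\alpha < 2$, which include infinite simple groups (Corollary~1.7 of~\cite{MB}). However, F{\o}lner functions can grow arbitrarily fast~\cite{Er2}, and we do not settle the conjecture for all amenable groups.

Here is the idea. The cost of a finite family of functions on~$X$ is the total measure of their supports. In the factor generated by the family, sets can be cut into pieces as in dimension zero, with a loss bounded by the cost. So towers exist as soon as some factor of small cost is nearly free. Minimality gives factors of small cost with large orbits. But a given element $k \neq e$ may fix a set of large measure in such a factor, as in the examples of Joseph~\cite{Jo}. Freeness of $X$ lets us separate a point from its translate by~$k$ by adding more functions, though we can afford this only on a sparse set.

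The new point is that a sparse set is enough. We choose the points to be separated one after another, each among those which are still fixed. Wherever fixed points remain abundant, the orbits of the new factor then satisfy an isoperimetric inequality like that of Erschler~\cite{Er1} for a wreath product over the old orbits. Repeating the construction, we find that F{\o}lner sets containing many fixed points must be larger than any prescribed iterated exponential. Since the orbits are quotients of~$G$, few fixed points can remain.

Section~\ref{Sec_Cost} introduces factors of small cost, and Section~\ref{Sec_Rokh} obtains towers from those which are nearly free. Sections \ref{Sec_Fold} and~\ref{Sec_Fix} contain the isoperimetric argument. Section~\ref{Sec_Comp} supplies comparison, adapting the zero dimensional work of Glasner and Liu~\cite{GL}. The main results are assembled in Section~\ref{Sec_Main}, and Section~\ref{Sec_Prob} discusses what is left open.

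\section{Factors of small cost}\label{Sec_Cost}

We fix terminology and prove a cutting lemma which is used in all three main steps of the proof.

\begin{cnv}\label{Cv_Basic}
Throughout, $G$ is a countably infinite amenable group acting freely on a nonempty compact metric space~$X$. For a Borel subset $E$ of a compact metric $G$-space~$Y$, let $\ocap (E)$ be the supremum of $\mu (E)$ over the invariant probability measures~$\mu$. Invariant measures lift along factor maps, so $\ocap$ is preserved by pullback. We use two standard facts about a closed set $E$ with $\ocap (E) < \gamma$. Some neighborhood of $E$ satisfies the same inequality. Also, there is a nonempty finite set $T \subset G$ such that $| \{ g \in T \colon g y \in E \} | \leq \gamma | T |$ for all $y \in Y$.
\end{cnv}

\begin{ntn}
A \emph{stack} over $Y$ is a subset of $Y \times \{ 1, \ldots, n \}$ for some~$n$. Its measure is the sum of the measures of its sheets. We write $A + B$ for the disjoint union of two stacks, placed on separate sheets, and $n A$ for the sum of $n$ copies of~$A$. A \emph{translation} is a map $(y, i) \mapsto (g y, i')$ from one sheet to another.

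For compact~$A$, write $A \prec B$ if $A$ is a union of finitely many compact sets which have pairwise disjoint translates in~$B$. For open~$A$, we require this of all compact subsets. The relation is transitive and additive, and it implies $\mu (A) \leq \mu (B)$ for invariant~$\mu$. If $B$ is open, the compact sets can be enlarged to open sets. So we recover the usual dynamical subequivalence, and for compact $A$ the relation $A \prec B$ persists for a compact neighborhood of~$A$.
\end{ntn}

\begin{dfn}[Section~3 of~\cite{Na}]
A \emph{marker set} is an open set $U \subset X$ with $G U = X$. The action has the \emph{marker property} if for every finite $L \subset G$ there is a marker set $U$ whose translates $g U$, for $g \in L$, are pairwise disjoint. (Then $\ocap (U) \leq 1 / | L |$.) Free minimal actions have this property.

A \emph{castle} consists of finitely many open sets $B_i$ (the bases) and finite sets $S_i \subset G$ (the shapes) such that the sets $s B_i$, for all $i$ and all $s \in S_i$, are pairwise disjoint. Its \emph{remainder} is the complement of their union. The action has the \emph{uniform Rokhlin property} if there are castles with arbitrarily invariant shapes whose remainders have arbitrarily small $\ocap$. It has \emph{comparison} if $A \prec B$ whenever $A \subset X$ is closed, $B \subset X$ is open, and $\mu (A) < \mu (B)$ for all invariant~$\mu$.
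\end{dfn}

\begin{ntn}
A \emph{family} is a finite indexed family $\Phi$ of continuous functions $X \to [0, 1]$. Set $\pi_{\Phi} (x) = (\ph (h x))_{\ph \in \Phi, \, h \in G}$. The image $Y_{\Phi}$ of $\pi_{\Phi}$ is a factor of~$X$, usually not free, and each $\ph \in \Phi$ descends to it. Define an open stack over $Y_{\Phi}$ and a number by
\[
V_{\Phi} = \sum_{\ph \in \Phi} \{ \ph > 0 \}
\qquad \text{and} \qquad
\cost (\Phi) = \sup_{\mu} \mu (V_{\Phi}).
\]
Fix a summable function $\omega \colon G \to (0, 1]$ with $\omega (e) = 1$, and set
\[
\rho_{\Phi} (x, x') = \sum_{\ph \in \Phi} \sum_{h \in G} \omega (h) | \ph (h x) - \ph (h x') |.
\]
This pseudometric is the pullback of a compatible metric on~$Y_{\Phi}$, and it increases with~$\Phi$. We write $\Fix (k)$ for the set of points fixed by $k$ in the factor under discussion.
\end{ntn}

The next proof cuts different translates of a function at different values. Similar staggering appears in \cite{Ln} and~\cite{Na}. It is essential that the loss depends on neither the cover nor the number of sheets.

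\begin{lem}\label{L_Cut}
Let $A$ be a compact stack over $Y_{\Phi}$, and let $\mathcal{U}$ be an open cover of~$A$. Then $A = A' \cup W$, where $W$ is compact, $W \prec V_{\Phi}$, and $A'$ is a finite disjoint union of compact sets each contained in a member of~$\mathcal{U}$.
\end{lem}

\begin{proof}
By compactness there are a finite set $L \subset G$ and $\delta > 0$ with the following property. If a subset of $A$ lies in one sheet, and $\ph (h y)$ varies by at most $\delta$ on it for all $\ph \in \Phi$ and $h \in L$, then it lies in a member of~$\mathcal{U}$.

For each sheet $i$ and each $h \in L$, choose a finite union $I_{i, h} \subset (0, 1)$ of nondegenerate closed intervals. Do this so that the sets $I_{i, h}$ are pairwise disjoint and the components of $[0, 1] \setminus \operatorname{int} (I_{i, h})$ have length at most~$\delta$. Let $W$ be the union of the sets
\[
W_{i, h, \ph} = \{ (y, i) \in A \colon \ph (h y) \in I_{i, h} \}.
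\]
Translating $W_{i, h, \ph}$ by $h$ into the sheet of $V_{\Phi}$ indexed by~$\ph$ shows that $W \prec V_{\Phi}$. Let $A'$ consist of all $(y, i) \in A$ such that $\ph (h y) \notin \operatorname{int} (I_{i, h})$ for all $\ph$ and~$h$. Partition $A'$ according to $i$ and the components containing the numbers $\ph (h y)$.
\end{proof}

\section{Rokhlin towers from nearly free factors}\label{Sec_Rokh}

In this section we reduce the uniform Rokhlin property to a statement about fixed points. The plan is that of Theorem~C of~\cite{Na}: bound the number of sets in a cover, then run a local tiling procedure. We use Linial's method~\cite{Li} for reducing the number of colors.

Let $K \subset G \setminus \{ e \}$ be finite and symmetric. A set $E$ is \emph{$K$-independent} if $k E \cap E = \varnothing$ for all $k \in K$. A compact $K$-independent set has a $K$-independent neighborhood.

\begin{lem}\label{L_Color}
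There is $m > | K |$, depending only on $| K |$, with the following property. Let $\Phi$ be a family, and let $Z \subset Y_{\Phi}$ be a closed set disjoint from $\bigcup_{k \in K} \Fix (k)$. Then there are disjoint compact $K$-independent sets $E_1, \ldots, E_m \subset Z$ such that $\ocap ( Z \setminus \bigcup_a E_a ) \leq 2 \cost (\Phi)$.
\end{lem}

\begin{proof}
Choose $j_0 \geq 2$ with $2^{j_0} > 2 | K |$. Set $m = 8^{j_0}$ and $c = \cost (\Phi)$. Suppose $j > j_0$ and $Z$ is a union of $8^j$ compact $K$-independent sets. We claim that there is $Z' \subset Z$ which is a union of $8^{j - 1}$ such sets and satisfies $\ocap (Z \setminus Z') \leq 2^{j_0 - j} c$.

Set $r = 2^{j - j_0}$, and enlarge the given sets to open $K$-independent sets~$U_a$. Lemma~\ref{L_Cut}, applied to $r Z$, gives $Z_1, \ldots, Z_r \subset Z$ such that $Z_i$ is a disjoint union of compact sets $Z_{i, a} \subset U_a$ and $\sum_i \mu (Z \setminus Z_i) \leq c$ for all invariant~$\mu$. Put $Z' = \bigcup_i Z_i$ and $N_a = \bigcup_i Z_{i, a}$. Then $\ocap (Z \setminus Z') \leq c / r$, and no point is in more than $r$ of the sets~$N_a$.

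Identify the indices $a$ with the polynomials of degree at most~$2$ over the field $\mathbb{F}$ with $2^j$ elements, and let $P_a \subset \mathbb{F}^2$ be the graph of~$a$. For $t \in \mathbb{F}^2$ define the open set
\[
O_t = \{ y \colon k y \notin N_b \text{ whenever } k \in K \text{ and } t \in P_b \}.
\]
Let $y \in N_a$. At most $r | K |$ of the sets $N_b$ meet $K y$, and $N_a$ is not one of them. The corresponding graphs cover at most $2 r | K | < 2^j$ points of~$P_a$. So $y \in O_t$ for some $t \in P_a$. We can therefore write $N_a = \bigcup_{t \in P_a} N_{a, t}$ with $N_{a, t} \subset O_t$ compact. For each~$t$, the set $\bigcup_a N_{a, t}$ is $K$-independent. There are $4^j \leq 8^{j - 1}$ values of~$t$, which proves the claim.

By compactness, the hypothesis of the claim holds for some~$j$. Applying the claim repeatedly, we reach $m$ sets with total loss at most~$c$. One more application of Lemma~\ref{L_Cut} makes them disjoint, with a further loss of at most~$c$.
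\end{proof}

\begin{prp}\label{P_Crit}
Suppose that for every $k \in G \setminus \{ e \}$ and every $\ep > 0$ there is a family $\Phi$ such that $\cost (\Phi) < \ep$ and $\ocap (\Fix (k)) < \ep$ in~$Y_{\Phi}$. Then the action on $X$ has the uniform Rokhlin property.
\end{prp}

\begin{proof}
Let $K_1 \subset K_2 \subset \cdots$ be finite symmetric sets with union $G \setminus \{ e \}$, and let $m_j$ be given by Lemma~\ref{L_Color} for~$K_j$. For each $j$ and each $\eta > 0$ there are disjoint open $K_j$-independent sets $O_{j, 1}, \ldots, O_{j, m_j} \subset X$ such that
\begin{equation}\label{Eq_Col}
\ocap \Big( X \setminus \bigcup_a O_{j, a} \Big) < \eta.
\end{equation}
To get them, combine the families given by the hypothesis for $k \in K_j$ and small~$\ep$. Apply Lemma~\ref{L_Color} to the complement of a small open neighborhood of $\bigcup_{k \in K_j} \Fix (k)$, enlarge the resulting sets slightly, and pull back to~$X$.

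Let $\Sigma$ be the space of all sequences $c = (c_j)$ of functions $c_j \colon G \to \{ 1, \ldots, m_j \}$ with $c_j (k g) \neq c_j (g)$ for all $k \in K_j$ and $g \in G$. The formula $(h c)_j (g) = c_j (g h)$ defines a free action on this zero dimensional compact metric space. Let $\ep > 0$. By Theorem~3.13 of~\cite{KS}, $\Sigma$ has a castle with shapes $S_i$ as invariant as we like, and with remainder $R$ satisfying $\ocap (R) < \ep$. We may shrink its bases $B_i$ to be clopen. Choose $J$ and a finite set $L \subset G$ such that membership of $c$ in each $B_i$ depends only on the values $c_j (g)$ for $j \leq J$ and $g \in L$. Set $D = \bigcup_i L S_i^{-1}$.

For $j \leq J$ choose sets as in~(\ref{Eq_Col}) with $\eta = \ep / (J | D |)$, and set $X_0 = \bigcap_{j \leq J} \bigcup_a O_{j, a}$. Say that $c \in \Sigma$ \emph{fits} $x \in X$ if $c_j (g) = a$ whenever $j \leq J$ and $g x \in O_{j, a}$. Some $c$ fits~$x$, because $m_j > | K_j |$ allows the missing values to be filled in one at a time. If $c$ fits~$x$, then $h c$ fits~$h x$.

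Let $B_i'$ be the set of all $x$ such that $L x \subset X_0$ and some (equivalently, every) $c$ which fits $x$ is in~$B_i$. This set is open. If $x \in s B_i'$ and $c$ fits~$x$, then $c \in s B_i$. So the bases $B_i'$ and the shapes $S_i$ form a castle in~$X$. Let $R'$ be its remainder. If $c$ fits $x$ and $g x \in R'$, then $g c \in R$ or $D g x \not\subset X_0$. Average over $g$ in a set $T$ as in Convention~\ref{Cv_Basic} for~$R$, and integrate over~$x$. For every invariant $\mu$ we get $\mu (R') \leq \ep + | D | \, \mu (X \setminus X_0) \leq 2 \ep$.
\end{proof}

\section{Folding finite sets}\label{Sec_Fold}

In this section and the next, $G$ is finitely generated, $k \in G \setminus \{ e \}$ is fixed, and $S$ is a finite symmetric generating set containing~$k$. We bound the number of points of a finite set which can stop being fixed by~$k$ along a chain of extensions. The bound does not depend on the length of the chain. Its logarithm arises from repeated halving, as in the edge isoperimetric inequality for the cube.

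Let $A$ be a finite subset of a $G$-set. A map $p$ from $A$ to a $G$-set is \emph{compatible} if $p (s a) = s p (a)$ whenever $s \in S$ and $a, s a \in A$.

\begin{lem}\label{L_Level}
Let $p \colon A \to Y$ be compatible. Number the points of each fiber $1, 2, \ldots$ in any order, and let $A_t$ be the set of points numbered~$t$. Then $p$ is injective on each~$A_t$, we have $| A_t | \leq | A | / 2$ for $t \geq 2$, and
\[
\sum_t \partial (p (A_t)) \leq \partial (A) - u,
\]
where $u$ is the number of points $a \in A$ which are alone in their fiber and satisfy $k a \neq a$ and $k p (a) = p (a)$.
\end{lem}

\begin{proof}
Set $m (y) = | p^{-1} (y) |$. Then $p (A_t) = \{ m \geq t \}$, and the first two assertions are clear. Also
\[
\sum_t \partial (p (A_t)) = \sum_{y \in Y} \sum_{s \in S} \max ( m (y) - m (s y), \, 0 ).
\]
The element $s$ maps $\{ a \in p^{-1} (y) \colon s a \in A \}$ injectively into $p^{-1} (s y)$. So the term for $(y, s)$ is at most $| \{ a \in p^{-1} (y) \colon s a \notin A \} |$, and these bounds add up to $\partial (A)$. If $a$ is counted by~$u$, then $k a \notin A$, since otherwise $k a$ would be a second point in the fiber. The term for $(p (a), k)$ is then~$0$ while its bound is~$1$.
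\end{proof}

\begin{lem}\label{L_Fold}
Let $Q_J \to Q_{J - 1} \to \cdots \to Q_0$ be equivariant maps of $G$-sets. Let $A$ be a nonempty finite subset of a $G$-set, let $p_J \colon A \to Q_J$ be compatible, and let $p_i \colon A \to Q_i$ be the compositions. Let $D_1, \ldots, D_J \subset A$, and assume that for each~$i$:
\begin{enumerate}
\item\label{Fold_1}
If $a \in D_i$, then $k$ fixes $p_{i - 1} (a)$ but not $p_i (a)$.
\item\label{Fold_2}
The map $p_0$ is constant on~$D_i$.
\end{enumerate}
Set $D = \bigcup_i D_i$. Then there is a partition $\cP$ of~$A$ such that $p_0$ is injective on each part, $\sum_{B \in \cP} \partial (p_0 (B)) \leq \partial (A)$, and
\[
| D | \leq \partial (A) + 2 \sum_{B \in \cP} \min \big( | B \cap D |, \, \log_2 | A | \big).
\]
\end{lem}

\begin{proof}
The sets $D_i$ are disjoint by~(\ref{Fold_1}). We construct successively finer partitions $\cP_J, \ldots, \cP_0$ such that $p_i$ is injective on the parts of~$\cP_i$. Write $b_i = \sum_{B \in \cP_i} \partial (p_i (B))$. Lemma~\ref{L_Level} for $p_J$ gives $\cP_J$, with $b_J \leq \partial (A)$.

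Given $\cP_i$, identify each part $B$ with $p_i (B)$, and split it by applying Lemma~\ref{L_Level} to the map $p_i (B) \to Q_{i - 1}$. In each fiber, number the points of $D_i$ last. This defines $\cP_{i - 1}$. Call a point of $D_i$ \emph{solitary} if it is alone in its fiber at this step, and \emph{late} if its number is at least~$2$.

By~(\ref{Fold_1}) and Lemma~\ref{L_Level}, $D_i$ has at most $b_i - b_{i - 1}$ solitary points. So $b_0 \leq \partial (A)$, and there are at most $\partial (A)$ solitary points altogether. If a point of $D_i$ is neither solitary nor late, then the point numbered~$2$ in its fiber is also in~$D_i$, and is late. Hence $| D |$ is at most $\partial (A)$ plus twice the number of late points.

Take $\cP = \cP_0$, and let $B \in \cP$. By~(\ref{Fold_2}), $B$ contains at most one point of each~$D_i$. If that point is late, then the part of $\cP_{i - 1}$ containing $B$ is at most half as large as the part of $\cP_i$ containing~$B$. This happens for at most $\log_2 | A |$ values of~$i$. So $B$ contains at most $\min ( | B \cap D |, \log_2 | A | )$ late points.
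\end{proof}

\section{Removing fixed points}\label{Sec_Fix}

We now construct the factors required by Proposition~\ref{P_Crit}. A continuous function can test only approximately whether a point is fixed, so we first relate approximate stabilizers to exact ones. Given a finite set $\Omega \subset G$, a family~$\Phi$, $\theta > 0$, and $x \in X$, define a subgroup of $G$ by
\[
H (\Phi, \theta, x) = \big\langle g^{-1} g' \colon g, g' \in \Omega \text{ and } \rho_{\Phi} (g x, g' x) \leq \theta \big\rangle.
\]

\begin{lem}\label{L_Stab}
Fix $\Omega$, $\Phi$, a closed set $Z \subset Y_{\Phi}$, and $\eta > 0$. For all sufficiently small $\theta > 0$, the following hold for every $x \in X$, with $H = H (\Phi, \theta, x)$:
\begin{enumerate}
\item\label{Stab_1}
There is $y \in Y_{\Phi}$, fixed by~$H$, such that $g y \in Z$ whenever $g \in \Omega$ and $g \pi_{\Phi} (x) \in Z$.
\item\label{Stab_2}
If $g, g' \in \Omega$ and $g H = g' H$, then $\rho_{\Phi} (g x, g' x) < \eta$.
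\end{enumerate}
\end{lem}

\begin{proof}
Suppose the conclusion fails for $\theta_n \to 0$ and points~$x_n$. Passing to a subsequence, we may assume that $x_n \to x'$. We may also assume that the set of pairs $(g, g')$ used to generate~$H$ and the set $\{ g \in \Omega \colon g \pi_{\Phi} (x_n) \in Z \}$ do not depend on~$n$. Then $y = \pi_{\Phi} (x')$ is fixed by the generators of~$H$, and satisfies~(\ref{Stab_1}) for all~$n$. If $g H = g' H$, then $\rho_{\Phi} (g x_n, g' x_n) \to \rho_{\Phi} (g x', g' x') = 0$. So (\ref{Stab_2}) holds for large~$n$, a contradiction.
\end{proof}

The next result is the heart of the paper. Its force is that $C$ does not depend on~$r$.

\begin{prp}\label{P_Iso}
Suppose that the action on $X$ has the marker property. For every $j \geq 0$ and $\ep > 0$ there is a constant $C$ with the following property. For every integer $r \geq 1$ there are a family $\Phi$ and a closed set $Z \subset Y_{\Phi}$ such that $\cost (\Phi) < \ep$, $\ocap (Y_{\Phi} \setminus Z) < \ep$, and
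\begin{equation}\label{Eq_Iso}
| A \cap Z \cap \Fix (k) | \leq \ep | A | + C r \, \partial (A)
\end{equation}
for all $A \subset Y_{\Phi}$ with $| A | \leq \exp_j (r)$.
\end{prp}

\begin{proof}
We use induction on~$j$. For $j = 0$, choose a marker set $U$ with more than $\max (r, 1 / \ep)$ disjoint translates. Let $\Phi$ consist of one function $\ph$ with $\{ \ph > 0 \} = U$. Every orbit in $Y_{\Phi}$ has more than $r$ points. So $1 \leq | A | \leq r$ implies $\partial (A) \geq 1$, and we can take $C = 1$ and $Z = Y_{\Phi}$.

Assume the result for~$j$, and let $\ep > 0$.

\smallskip
\emph{Step 1: The constants.}
Since $k$ has no fixed points in~$X$, finitely many closed sets $N$ with $k N \cap N = \varnothing$ cover~$X$. So there are continuous functions $\psi_1, \ldots, \psi_d \colon X \to [0, 1]$ such that
\begin{equation}\label{Eq_Psi}
\text{for every $w \in X$ there is $l$ with $\psi_l (w) = 1$ and $\psi_l (k w) = 0$.}
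\end{equation}
By the marker property there are a continuous function $\lambda \colon X \to [0, 1]$ and a ball $F \subset G$ about $e$ in the word metric such that
\[
\ocap ( \{ \lambda > 0 \} ) < \frac{\ep}{2 d}
\qquad \text{and} \qquad
F \cdot \{ \lambda = 1 \} = X.
\]
Set $n = | F^2 |$, and choose an integer $M > 2 n / \ep$. Let $C_0$ be the constant for $j$ and $1 / M$, and set $C = 2 n (1 + C_0 M)$.

Now let $r \geq 1$. Let $\Phi_0$ and $Z_0$ be given by the induction hypothesis with $1 / M$ and $M r$ in place of $\ep$ and~$r$. Set $t = \exp_j (r)$. Since $2^{M s} \geq M 2^s$ for $s \geq 1$, we have $\exp_j (M r) \geq M t$. Thus
\begin{equation}\label{Eq_Ind}
| B \cap Z_0 \cap \Fix (k) | \leq \frac{| B |}{M} + C_0 M r \, \partial (B)
\end{equation}
for all $B \subset Y_{\Phi_0}$ with $| B | \leq M t$. We must prove~(\ref{Eq_Iso}) for sets of size at most~$2^t$. Let $\Omega \subset G$ be the ball of radius~$2^t$.

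\smallskip
\emph{Step 2: The new functions.}
Choose $\theta_1 \in (0, 1]$ such that Lemma~\ref{L_Stab}(\ref{Stab_1}) holds for $\Phi_0$ and $Z_0$ with $\theta = 3 \theta_1$. By Lemma~\ref{L_Cut} there are disjoint compact sets $L_1, \ldots, L_q \subset Y_{\Phi_0}$ such that every set $f L_{\alpha}$, for $f \in F$, has $\rho_{\Phi_0}$-diameter at most~$\theta_1$, and
\[
\ocap \Big( Y_{\Phi_0} \setminus \bigcup_{\alpha} L_{\alpha} \Big) \leq \cost (\Phi_0) < \frac{1}{M}.
\]
Choose continuous functions $\chi_{\alpha} \colon X \to [0, 1]$ with disjoint supports such that $\chi_{\alpha} = 1$ on the preimage of~$L_{\alpha}$. List the elements of $\{ 1, \ldots, q \} \times F$ as $(\alpha_i, f_i)$ for $i = 1, \ldots, J$.

We define families $\Phi_1 \subset \cdots \subset \Phi_J$ and numbers $\theta_2, \ldots, \theta_{J + 1}$ recursively. Write $\rho_i = \rho_{\Phi_i}$, and for $s \in \R$ write $[s] = \min (1, \max (0, s))$. Given $\Phi_{i - 1}$ and~$\theta_i$, define continuous functions on $X$ by
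\begin{align*}
\delta_i (z) & = \theta_i^{-1} \rho_{i - 1} (f_i z, \, k f_i z), \\
\tau_i (z) & = \lambda (z) \, \chi_{\alpha_i} (z) \, [2 - \delta_i (z)] \prod_{i' < i, \ \alpha_{i'} = \alpha_i} [\delta_{i'} (z) - 2].
\end{align*}
Roughly, $\tau_i (z) > 0$ says that $f_i z$ is the first point of $F z$ which still looks fixed when its turn comes. Form $\Phi_i$ by adjoining to $\Phi_{i - 1}$ the $d$ functions
\[
w \mapsto \tau_i (f_i^{-1} w) \, \psi_l (w), \qquad l = 1, \ldots, d.
\]
Then choose $\theta_{i + 1} \in (0, \theta_i]$ such that Lemma~\ref{L_Stab}(\ref{Stab_2}) holds for $\Phi_i$ with $\eta = \theta_i$ and $\theta = 3 \theta_{i + 1}$.

Set $\Phi = \Phi_J$. If $\tau_i (z) > 0$ then $\delta_i (z) < 2$, so $\tau_{i'} (z) = 0$ for all $i' > i$ with $\alpha_{i'} = \alpha_i$. Since the $\chi_{\alpha}$ have disjoint supports, the sets $\{ \tau_i > 0 \}$ are pairwise disjoint subsets of $\{ \lambda > 0 \}$. Therefore, however large $J$ is,
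\[
\cost (\Phi) \leq \cost (\Phi_0) + d \cdot \ocap ( \{ \lambda > 0 \} ) < \ep.
\]
Let $Z$ be the closed set of all $y \in Y_{\Phi}$ such that the image of $F^2 y$ in $Y_{\Phi_0}$ is contained in $Z_0 \cap \bigcup_{\alpha} L_{\alpha}$. Then $\ocap (Y_{\Phi} \setminus Z) \leq 2 n / M < \ep$.

\smallskip
\emph{Step 3: A chain of $G$-sets.}
Let $A \subset Y_{\Phi}$ satisfy $1 \leq | A | \leq 2^t$. Both sides of~(\ref{Eq_Iso}) are additive over the components of the graph on $A$ defined by~$S$, so we may assume that this graph is connected. Choose $x \in X$ with $\pi_{\Phi} (x) \in A$. Write each $a \in A$ as $g_a \pi_{\Phi} (x)$, with $g_a$ of length less than~$2^t$. Then $g_a \in \Omega$ and $S g_a \subset \Omega$.

For $i = 0, \ldots, J$ set $H_i = H (\Phi_i, 3 \theta_{i + 1}, x)$. The $\rho_i$ increase and the $\theta_i$ decrease, so $H_0 \supset H_1 \supset \cdots \supset H_J$. Let $y_0 \in Y_{\Phi_0}$ be the point fixed by $H_0$ given by Lemma~\ref{L_Stab}(\ref{Stab_1}). We have equivariant maps
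\[
G / H_J \to \cdots \to G / H_1 \to Y_{\Phi_0},
\]
the last being $g H_1 \mapsto g y_0$. Define $p_i (a) = g_a H_i$ for $i \geq 1$, and $p_0 (a) = g_a y_0$. If $s \in S$ and $a, s a \in A$, then $\rho_J (s g_a x, g_{s a} x) = 0$, so $s g_a H_J = g_{s a} H_J$. Thus $p_J$ is compatible.

\smallskip
\emph{Step 4: The sets $D_i$.}
Let $D_i$ be the set of all $b \in A$ whose image in $Y_{\Phi_0}$ lies in $Z_0 \cap f_i L_{\alpha_i}$ and which satisfy
\begin{equation}\label{Eq_Event}
\rho_{i - 1} (g_b x, \, k g_b x) \leq 3 \theta_i
\qquad \text{and} \qquad
\rho_i (g_b x, \, k g_b x) \geq \theta_i.
\end{equation}
The first inequality implies that $k$ fixes $g_b H_{i - 1}$, and hence $p_{i - 1} (b)$. The second implies, by the choice of $\theta_{i + 1}$, that $k$ does not fix $p_i (b)$. If $b, b' \in D_i$ then $\rho_0 (g_b x, g_{b'} x) \leq \theta_1$, so $g_b H_0 = g_{b'} H_0$ and $p_0 (b) = p_0 (b')$. The hypotheses of Lemma~\ref{L_Fold} therefore hold. Moreover, the choice of $y_0$ shows that $D = \bigcup_i D_i$ satisfies $p_0 (D) \subset Z_0 \cap \Fix (k)$.

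We claim that if $a \in Z \cap \Fix (k)$ and $F^2 a \subset A$, then $F^2 a$ meets~$D$. Write $g_a x = f z$ with $f \in F$ and $\lambda (z) = 1$. Since $a \in Z$, the point $\pi_{\Phi_0} (z)$ is in some~$L_{\alpha}$. Since $k a = a$, we have $\delta_i (z) = 0$ when $(\alpha_i, f_i) = (\alpha, f)$. So there is a least $i$ with $\alpha_i = \alpha$ and $\delta_i (z) < 3$. For this~$i$, all factors in the product over $i'$ in $\tau_i (z)$ equal~$1$. If $\delta_i (z) \leq 1$, then $\tau_i (z) = 1$, and (\ref{Eq_Psi}) gives
\[
\rho_i (f_i z, k f_i z) \geq 1 \geq \theta_i.
\]
If $\delta_i (z) > 1$, then already
\[
\rho_i (f_i z, k f_i z) \geq \rho_{i - 1} (f_i z, k f_i z) > \theta_i.
\]
Set $b = f_i f^{-1} a \in F^2 a$. The points $g_b x$ and $f_i z$ have the same image in~$Y_{\Phi}$, so (\ref{Eq_Event}) holds in both cases. The image of $b$ in $Y_{\Phi_0}$ is in $f_i L_{\alpha}$, and it is in $Z_0$ because $a \in Z$. So $b \in D_i$, proving the claim.

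If $a \in A$ and $F^2 a \not\subset A$, then $F^2 a$ contains a point of $A$ with a neighbor outside~$A$. There are at most $n \, \partial (A)$ such points~$a$. With the claim, this gives
\begin{equation}\label{Eq_Count}
| A \cap Z \cap \Fix (k) | \leq n \, \partial (A) + n | D |.
\end{equation}

\smallskip
\emph{Step 5: The estimate.}
Let $\cP$ be the partition from Lemma~\ref{L_Fold}, and let $B \in \cP$. If $| B | > M t$, then $\log_2 | A | \leq t < | B | / M$. If $| B | \leq M t$, then (\ref{Eq_Ind}) applies to $p_0 (B)$ and bounds $| B \cap D |$. In both cases,
\[
\min \big( | B \cap D |, \, \log_2 | A | \big) \leq \frac{| B |}{M} + C_0 M r \, \partial (p_0 (B)).
\]
Lemma~\ref{L_Fold} now gives
\[
| D | \leq \partial (A) + \frac{2 | A |}{M} + 2 C_0 M r \, \partial (A).
\]
Substituting in~(\ref{Eq_Count}), and using the choices of $M$ and~$C$, we obtain~(\ref{Eq_Iso}).
\end{proof}

\begin{cor}\label{C_Fix}
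Suppose that $G$ has finite F{\o}lner height and the action on $X$ has the marker property. Then for every $\ep > 0$ there is a family $\Phi$ such that $\cost (\Phi) < \ep$ and $\ocap (\Fix (k)) < 3 \ep$ in~$Y_{\Phi}$.
\end{cor}

\begin{proof}
Choose $j$ with $\Fol (n) \leq \exp_j (n)$ for infinitely many~$n$. Let $C$ be the constant of Proposition~\ref{P_Iso} for $j + 1$ and~$\ep$. Take one of these $n$ so large that $r = \lceil \log_2 n \rceil \geq 1$ satisfies $C r / n \leq \ep$. There is a nonempty set $T \subset G$ with $\partial (T) \leq | T | / n$ and $| T | \leq \exp_{j + 1} (r)$. Let $\Phi$ and $Z$ be given by the proposition for this~$r$.

Let $y \in Y_{\Phi}$. Apply Lemma~\ref{L_Level} to the compatible map $g \mapsto g y$ on~$T$, and apply~(\ref{Eq_Iso}) to the images of the resulting parts. Adding, we get
\[
| \{ g \in T \colon g y \in Z \cap \Fix (k) \} | \leq \ep | T | + C r \, \partial (T) \leq 2 \ep | T |.
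\]
Integration over $y$ gives $\ocap (Z \cap \Fix (k)) \leq 2 \ep$. Finally, $\ocap (Y_{\Phi} \setminus Z) < \ep$.
\end{proof}

\section{Comparison}\label{Sec_Comp}

The remainders of our castles are small in measure, and we need them to be small for~$\prec$. We follow the scheme used by Glasner and Liu~\cite{GL} in dimension zero: first pass from $3 A \prec 2 B$ to $A \prec B$, and then use this to absorb sets which have many disjoint copies. Lemma~\ref{L_Cut} and a separation argument take the place of zero dimensionality. Step~2 below is the augmenting path method of~\cite{HK}, in the local form of~\cite{EL}. In this section $G$ need not be finitely generated.

\begin{lem}\label{L_Match}
Let $m \in \{ 2, 3 \}$. Let $A$ and $B$ be stacks over~$Y_{\Phi}$, with $A$ a finite disjoint union of compact pieces. For $j = 1, \ldots, m$, let $\iota_j \colon A \to B$ be a translation on each piece, and let $\sigma_j \colon A \to \{ \pm 1 \}$ be constant on each piece. Suppose that $(a, j) \mapsto (\iota_j (a), \sigma_j (a))$ is injective. Then for every integer $R \geq 1$ there is a compact set $A_0 \subset A$ such that $R A_0 \prec A$, and $A_1 \prec B$ for every compact set $A_1 \subset A \setminus A_0$. If $m = 3$, we can take $A_0 = \varnothing$.
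\end{lem}

\begin{proof}
Call $(a, j)$ a \emph{half edge} at~$a$, with sign $\sigma_j (a)$. Two distinct half edges are \emph{partners} if they have the same image in~$B$; their signs are then opposite. Let $Z$ be the largest subset of $A$ such that every half edge at a point of $Z$ has a partner at a point of~$Z$. By compactness, $Z$ is closed and the partner map is a continuous involution of $Z \times \{ 1, \ldots, m \}$. So $Z$ is the vertex set of an $m$-regular graph, with loops and multiple edges allowed. Fix group elements implementing the maps $\iota_j$ on the pieces. Crossing an edge is then a specified translation, which depends in a locally constant way on the half edge.

A \emph{selection} consists of a clopen set $D \subset Z$ and a locally constant choice of one half edge at each point of~$D$, such that no two chosen half edges are partners.

\smallskip
\emph{Step 1: An initial selection.}
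If $m = 2$, take $D = \varnothing$. Suppose $m = 3$, and let $A$ have $n$ sheets. Choose a finite set $F \subset G$ with $| F \cap s^{-1} F | > \frac{2}{3} | F |$ for each of the finitely many elements $s$ attached to edges. Pull the graph back to $X \times \{ 1, \ldots, n \}$. For a vertex $v = (x, i)$ and $g \in F$, let $C (v, g)$ be the component of $v$ in the subgraph induced on $F g^{-1} x \times \{ 1, \ldots, n \}$.

Let $\widetilde{D}$ be the set of vertices whose ball of radius $n | F |$ induces a tree. For $v \in \widetilde{D}$, let $q (v, j)$ be the average over $g \in F$ of the proportion of the tree $C (v, g)$ which lies beyond the half edge $(v, j)$. Then $\sum_j q (v, j) \leq 1$. At $v$ we choose the first $j$ with $q (v, j) \leq \frac{1}{3}$.

Suppose $(v, j)$ and $(v', j')$ are partners, with $v = (x, i)$ and $v' = (s x, i')$ in~$\widetilde{D}$. For $g \in F \cap s^{-1} F$ we have $C (v, g) = C (v', s g)$, and the two proportions add up to~$1$. So $q (v, j) + q (v', j') > \frac{2}{3}$, and the two half edges are not both chosen. Since the action on $X$ is free, membership in $\widetilde{D}$ and the values of $q$ depend only on the translations along paths of bounded length. So the construction descends to a selection on a clopen set $D \subset Z$.

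\smallskip
\emph{Step 2: Enlarging the selection.}
Points of $Z \setminus D$ are \emph{roots}. The \emph{parent} of $a \in D$ is the other end of its chosen edge. The \emph{depth} of a vertex is the number of steps from child to parent needed to reach a root, and is infinite if no root is reached. The descendants of the various roots form disjoint trees. An edge is \emph{unused} if neither of its halves is chosen.

Suppose that no unused edge meets a vertex of depth less than~$l$, and fix a sign. Consider each tree which has, at a vertex of depth~$l$, a half of an unused edge with this sign. Take the first such half edge in the lexicographic order of paths from the root, and choose it. Let each earlier vertex on that path choose the edge to the next vertex. The trees are disjoint and the new half edges on unused edges all have the same sign. The rule looks only a bounded distance along the graph. So the result is again a selection, whose domain contains~$D$.

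No edge has become unused, and vertices outside the altered trees keep their depth. A vertex in an altered tree now has depth greater than~$l$. Indeed, to reach a root it must enter an unaltered tree through a formerly unused edge, and therefore at depth at least~$l$. So, after doing this for both signs, no unused edge meets a vertex of depth at most~$l$.

Carry this out for $l = 0, 1, \ldots, R$, and let $A_0$ be the set of remaining roots. The ball of radius $R$ about a root now induces a tree consisting of its descendants. If $m = 3$, take $R \geq n | F |$. Every root would then belong to the domain of the initial selection, so $A_0 = \varnothing$. If $m = 2$, moving $1, 2, \ldots, R$ steps away from each root, starting along its first half edge, shows that $R A_0 \prec A$.

\smallskip
\emph{Step 3: Passing from $Z$ to~$A$.}
By the Tietze Extension Theorem there are continuous functions $w_j \colon A \to [\frac{1}{m}, 1]$ such that, for $a \in Z$, we have $w_j (a) = 1$ if $(a, j)$ is chosen and $w_j (a) = \frac{1}{m}$ otherwise. Set $E = \bigcup_j \iota_j (A)$. For $f \in C (E, \R)$ define
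\[
(\Delta f) (a) = \sum_{j = 1}^m w_j (a) \sigma_j (a) f (\iota_j (a)).
\]
There is $f_0 \in C (E, \R)$ whose value on the image of each edge of $Z$ is the sign of its chosen half, or zero if the edge is unused. Then $\Delta f_0 \geq \frac{1}{m}$ on $Z \setminus A_0$.

Let $A_1 \subset A \setminus A_0$ be compact. We claim that $\Delta f > 0$ on $A_1$ for some~$f$. If not, the Hahn--Banach Theorem gives a probability measure $\nu$ on $A_1$ with $\int \Delta f \, d \nu = 0$ for all~$f$. This says that the two measures
\[
\sum_j (\iota_j)_* \big( w_j 1_{\{ \sigma_j = 1 \}} \nu \big)
\qquad \text{and} \qquad
\sum_j (\iota_j)_* \big( w_j 1_{\{ \sigma_j = - 1 \}} \nu \big)
\]
are equal. Comparing their supports, we see that every half edge at a point of $\operatorname{supp} (\nu)$ has a partner at a point of $\operatorname{supp} (\nu)$. So $\operatorname{supp} (\nu) \subset Z \setminus A_0$, which contradicts $\int \Delta f_0 \, d \nu = 0$.

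With $f$ as in the claim, the open sets $\{ a \in A \colon \sigma_j (a) f (\iota_j (a)) > 0 \}$ cover~$A_1$. The maps $\iota_j$ are injective on them and have disjoint images, since the sign of $f$ at a point admits at most one half edge. Shrinking to compact sets gives $A_1 \prec B$.
\end{proof}

\begin{lem}\label{L_Cancel}
Let $\Phi$ be a family such that $\{ \ph > 0 \}$ is a marker set for some $\ph \in \Phi$, and set $V = V_{\Phi}$. If $A$ is a compact stack over $Y_{\Phi}$ and $2^h A \prec 2^h V$ for some $h \geq 0$, then $A \prec 9 V$.
\end{lem}

\begin{proof}
Suppose that $A$ is compact, $B$ is open, and $m A \prec 2 B$ with $m \in \{ 2, 3 \}$. This relation is implemented by $m$ open covers of~$A$. Apply Lemma~\ref{L_Cut} to their common refinement. We get $A = A' \cup W$ with $W \prec V$, such that Lemma~\ref{L_Match} applies to $A'$ and~$B$. The signs record which copy of $B$ is used.

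For $m = 3$, we conclude that $3 A \prec 2 B$ implies $A \prec B + V$. In particular, $3^j A \prec (2^j + 2) V$ implies $3^{j - 1} A \prec (2^{j - 1} + 2) V$. So
\begin{equation}\label{Eq_Weak}
3^j A \prec 2^j V \quad \text{implies} \quad A \prec 3 V.
\end{equation}
For $m = 2$, use the marker set to choose $j$ with $A' \prec 2^j V$, and apply Lemma~\ref{L_Match} with $R = 3^j$. By~(\ref{Eq_Weak}) we have $A_0 \prec 3 V$, and the same holds for a compact neighborhood of~$A_0$. So $2 A \prec 2 B$ implies $A \prec B + 4 V$. In particular, $2^j A \prec (2^j + 8) V$ implies $2^{j - 1} A \prec (2^{j - 1} + 8) V$. The lemma follows by downward induction from $j = h$.
\end{proof}

\begin{prp}\label{P_Comp}
If the action on $X$ has the marker property and the uniform Rokhlin property, then it has comparison.
\end{prp}

\begin{proof}
By Theorem~3.20 of~\cite{Na}, it suffices to find, for every marker set~$B$, castles with arbitrarily invariant shapes whose remainders $R$ satisfy $R \prec B$. By Lemma~3.11 of~\cite{Na} there is a marker set $U$ with $18 U \prec B$. By Lemma~3.19 of~\cite{Na}, the bases $B_i$ of any castle with sufficiently invariant shapes satisfy $\sum_i B_i \prec U$. Suppose that $N$ translates of $U$ cover~$X$, and choose such a castle with $\ocap (R) < 1 / (2 N)$.

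Let $\Phi$ consist of functions whose sets of positivity are $U$ and the sets~$B_i$. Then $R$ is the preimage of a closed set $A \subset Y_{\Phi}$. Take $T$ as in Convention~\ref{Cv_Basic} for $A$ and $\gamma = 1 / (2 N)$. Choose $h$ and $T' \subset T$ with $| T' | = 2^h \geq | T | / 2$. No point lies in more than $p = \lfloor 2^h / N \rfloor$ of the sets $g^{-1} A$ for $g \in T'$.

We use the following fact: if no point lies in more than $p$ of the compact sets $A_1, \ldots, A_n \subset Y_{\Phi}$, then $\sum_i A_i \prec p Y_{\Phi}$. Indeed, the sets $\bigcap_{i \in I} A_i$ with $| I | = p$ are disjoint, so they have disjoint compact neighborhoods~$N_I$. Send each $A_{\min I} \cap N_I$ to the first copy of~$Y_{\Phi}$, remove $\operatorname{int} (N_I)$ from $A_{\min I}$, and use induction on~$p$.

Therefore $2^h A \prec p Y_{\Phi} \prec p N V_{\Phi} \prec 2^h V_{\Phi}$. Lemma~\ref{L_Cancel} gives $A \prec 9 V_{\Phi}$. Pulling back to~$X$, we get $R \prec 9 ( U + \sum_i B_i ) \prec 18 U \prec B$.
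\end{proof}

\section{The radius of comparison}\label{Sec_Main}

We first state the dynamical result. It answers Problem~F of~\cite{Na} for groups of finite F{\o}lner height, since, as shown there, its conclusion implies the covering property in that problem.

\begin{thm}\label{T_URPC}
Let $G$ be an infinite finitely generated group of finite F{\o}lner height. Every free action of $G$ on a compact metric space which has the marker property has the uniform Rokhlin property and comparison.
\end{thm}

\begin{proof}
For each $k \neq e$, apply Corollary~\ref{C_Fix} with a generating set containing~$k$. Then apply Propositions \ref{P_Crit} and~\ref{P_Comp}.
\end{proof}

\begin{thm}\label{T_Main}
Let $G$ be an infinite finitely generated group of finite F{\o}lner height, acting freely and minimally on a compact metric space~$X$. Then, in $[0, \infty]$,
\[
\rc (C^* (G, X)) = \tfrac{1}{2} \mdim (X, G).
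\]
\end{thm}

\begin{proof}
The action has the marker property, so Theorem~\ref{T_URPC} applies. For free minimal actions of amenable groups, the uniform Rokhlin property and comparison imply $\rc (C^* (G, X)) \leq \frac{1}{2} \mdim (X, G)$. This is Theorem~4.8 of~\cite{Ni1}, in the form stated in Theorem~1.3 of~\cite{Na}. For such actions, the uniform Rokhlin property implies the reverse inequality, by Theorem~1.2 of~\cite{EN2}, which builds on~\cite{OAI}.
\end{proof}

\begin{cor}\label{C_Equiv}
Under the hypotheses of Theorem~\ref{T_Main}, the following are equivalent:
\begin{enumerate}
\item $\mdim (X, G) = 0$.
\item The action has the small boundary property.
\item The action is almost finite.
\item $C^* (G, X)$ is $\mathcal{Z}$-stable.
\item $\rc (C^* (G, X)) = 0$.
\end{enumerate}
Moreover, if $\mdim (X, G) < d / 2$ for an integer~$d$, then $X$ embeds equivariantly in the shift on $([0, 1]^d)^G$.
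\end{cor}

\begin{proof}
Given the uniform Rokhlin property, (1) implies~(2) by a theorem of Niu; see Theorem~1.3 of~\cite{Na}. Given comparison, (2) implies~(3) by Theorem~6.1 of~\cite{KS}. That (3) implies~(4) is Theorem~12.4 of~\cite{Ke}, and that (4) implies~(5) is in~\cite{Ro}. Theorem~\ref{T_Main} shows that (5) implies~(1). The embedding statement follows from the uniform Rokhlin property and comparison, by Theorem~A of~\cite{Na}.
\end{proof}

Proposition~\ref{P_Crit} also applies to some groups without any bound on F{\o}lner sets. Following~\cite{Jo}, a group is \emph{allosteric} if it has a minimal topologically free action on a compact space which is not essentially free for some ergodic invariant probability measure.

\begin{cor}
The conclusions of Theorem~\ref{T_Main} and Corollary~\ref{C_Equiv} hold for every free minimal action of a countably infinite amenable group which is not allosteric.
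\end{cor}

\begin{proof}
Let $\ep > 0$. Choose finite sets $e \in F_1 \subset F_2 \subset \cdots$ with union~$G$ such that $\sum_n 1 / | F_n | < \ep$. Choose nonzero continuous functions $\ph_n \colon X \to [0, 1]$ such that the translates of $\{ \ph_n > 0 \}$ by $F_n$ are disjoint. Let $Y$ be the minimal factor generated by all the~$\ph_n$.

Let $k \neq e$. If $\Fix (k) \subset Y$ had nonempty interior, then every point of $Y$ would be fixed by one of finitely many conjugates of~$k$. This is false on $\{ \ph_n > 0 \}$ for large~$n$. So $Y$ is topologically free, and the hypothesis gives $\ocap (\Fix (k)) = 0$. The preimage of $\Fix (k)$ in $X$ is the decreasing intersection of the corresponding closed sets for the families $(\ph_1, \ldots, \ph_n)$. So one of these families satisfies the hypothesis of Proposition~\ref{P_Crit}. The rest of the proof is as before.
\end{proof}

\section{Open problems}\label{Sec_Prob}

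The conjecture~(\ref{Eq_PT}) remains open for general amenable groups. A group admitting a counterexample must be allosteric. If it is finitely generated, its F{\o}lner function must eventually exceed every iterated exponential.

Our argument stops for a definite reason. In Step~2 of the proof of Proposition~\ref{P_Iso}, the sets $L_{\alpha}$ are obtained by cutting the previous factor, and the loss is the cost of that factor. Each stage therefore needs a larger budget than the one before, and the constant $C$ grows with~$j$. The following question is a finite model of this difficulty.

\begin{qst}
Let $d \geq 1$ and $\ep > 0$. Does the following hold for all large~$n$? Let $N$ be a finite group generated by involutions $k_1, \ldots, k_n$, acting freely on a compact metric space~$W$. Suppose that for each $i$ there is a continuous map $u_i \colon W \to S^d$ with $u_i \circ k_i = - u_i$. Then there are continuous functions $f_i \colon W \to \R$ with $f_i \circ k_i = - f_i$ such that, for every $w \in W$, we have $f_i (g w) = 0$ for at most $\ep n | N |$ pairs $(i, g)$.
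\end{qst}

Finite generation is used at the start of the induction, to know that a small subset of a large orbit has nonempty boundary. A marker set for $G$ need not be a marker set for a subgroup, so the results do not pass to increasing unions in any evident way.

\begin{qst}
Does every free minimal action of a countably infinite locally finite group on a compact metric space have the uniform Rokhlin property?
\end{qst}

\end{document}
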